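\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\title[Counting automorphisms by height]{Counting free group automorphisms by height, and lattice points in Outer space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the automorphisms of the free group $F_n$, $n\geq 3$, which send every generator to a word of length at most $L$. As $L\to\infty$ with fixed parity, their number is asymptotic to a constant times $L^{n-2}(\sqrt3\cdot3\cdot5\cdots(2n-3))^L$, and the proportion which are fully irreducible tends to an explicit number strictly between $0$ and $1$. We deduce this from a lattice point theorem for Outer space. For any center and any orbit, a Lipschitz ball of radius $r$ contains $\exp((\Theta+o(1))e^r)$ orbit points, and almost all of them project to a fixed bounded subset of the free factor complex. We compute $\Theta$ for every pair of roses, and show that fully irreducible elements have density zero for a nonempty open set of centers.
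\end{abstract}

\maketitle

\section*{Introduction}

In this paper we combine Stallings folds, linear programming, and the action on homology to describe a random automorphism of the free group $F_n=\langle x_1,\dots,x_n\rangle$, $n\geq3$, when automorphisms are ordered by the \emph{height}
\[
\|\phi\|=\max_i|\phi(x_i)|,
\]
or by displacement in Outer space. In particular we find the probability that it is fully irreducible\footnote{This means that no positive power fixes the conjugacy class of a nontrivial proper free factor. The term used in \cite{rivin06} is \emph{strongly irreducible}.}.

Answering questions of I.~Kapovich, Rivin \cite{rivin06} showed that a long random product of generators almost certainly has irreducible characteristic polynomial in $\SL(n,\Z)$, is pseudo-Anosov in the mapping class group, and is fully irreducible in $\Aut(F_n)$. He conjectured that the first statement also holds for matrices ordered by height, and proved this in \cite{rivin08}. For mapping classes the role of height is played by displacement in Teichm\"uller space. There, Athreya, Bufetov, Eskin and Mirzakhani \cite{abem} counted the orbit points in a ball, and Maher \cite{maher} showed that almost all of them come from pseudo-Anosov elements with large translation length on the curve complex. In $\Out(F_n)$, fully irreducible elements are now known to be generic, and even exponentially generic, in every Cayley graph (Choi \cite{choi}, Ding and Yang \cite{dingyang}). We settle the case of free group automorphisms ordered by height, where genericity fails. Our results are these.

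\begin{enumerate}
\item For any points $X,Y$ of Outer space, the number of $\phi\in\Out(F_n)$ with $d(X,Y\phi)\leq r$ is $\exp((\Theta(X,Y)+o(1))e^r)$, where $\Theta>0$ is the maximum of finitely many linear programs. Almost all of these $\phi$ move a base point of the free factor complex by a bounded amount (Theorem \ref{general}). For roses we give a closed formula for $\Theta$, and describe the typical $\phi$ (Theorem \ref{roses}).
\item As $L\to\infty$ with fixed parity, the number of ordered bases of $F_n$ consisting of words of length at most $L$ is asymptotic to
\[
C_nL^{n-2}\bigl(\sqrt3\cdot3\cdot5\cdots(2n-3)\bigr)^L,
\]
with an explicit $C_n$ (Theorem \ref{bases}).
\item In the same limit, the probability that an automorphism of height at most $L$ is fully irreducible tends to an explicit $p_n$ with $0<p_n<1$ (Theorem \ref{density}). For example, $p_3\approx0.597$. In balls of Outer space this probability can tend to $0$, stay away from $0$ and $1$, or (for $n\geq4$) tend to $1$, according to the base points (Theorem \ref{three}).
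\end{enumerate}

The closest earlier results are those of Puder and Wu \cite{puderwu} and of Kapovich and Pfaff \cite{kp}. The former count single primitive elements: these have growth rate $2n-3$, and are typically conjugate to a word in which some letter occurs once\footnote{In rank two the growth rate is $\sqrt3$, and comes from conjugation \cite{rivin04}. Our factor $\sqrt3$ has the same origin.}. The latter give doubly exponential upper and lower bounds, which do not match, for the number of fully irreducible conjugacy classes of bounded translation length. Both obtain their lower bounds by multiplying a generator by an arbitrary word in the others. Our lower bound generalizes that construction, and the main work lies in showing that there is no other source of growth.

The paper is arranged as follows. Section \ref{graphs} collects facts about graphs and folds. In Section \ref{twisting} we define $\Theta$ and prove the lower bound, and in Section \ref{counting} we prove the upper bound. Section \ref{outer} draws the conclusions for Outer space, and Section \ref{rosesec} solves the linear programs for roses. In Section \ref{basesec} we count bases. In Section \ref{irred} we decide full irreducibility by the homological method of \cite{rivin06}, using a result on characteristic polynomials proved in the Appendix.

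\section{Generalities on graphs and folds}\label{graphs}

Graphs are finite, and the \emph{size} $|G|$ of a graph or a path is its number of edges. A \emph{core} graph has no vertices of valence less than $2$. Its vertices of valence at least $3$ are called \emph{natural}, and they cut it into \emph{natural edges}. A connected core graph of rank between $2$ and $n$ has at most $E=3n-3$ natural edges.

Throughout, $X$ and $Y$ are connected metric graphs of rank $n\geq3$ with all vertices natural, and $\ell$ denotes length. Let $\B(X,Y;L)$ be the set of homotopy classes of homotopy equivalences $X\to Y$ which contain an $L$-Lipschitz map. Markings of $X$ and $Y$ identify it with a subset of $\Out(F_n)$. If both graphs have volume $1$, this subset is
\[
\{\phi: d(X,Y\phi)\leq\log L\},
\]
where $d$ is the Lipschitz metric on Outer space (see \cite{fm}). Implied constants may depend on $X$ and $Y$.

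\subsection{Entropy}
The \emph{entropy} $h(H)$ of a connected metric graph is the exponential growth rate, in $t$, of the number of reduced edge paths of length at most $t$. It vanishes in rank at most $1$, and is unchanged by removing hanging trees. Let $H$ be a core graph of rank between $2$ and $n$. Consider the matrix indexed by oriented edges whose $(e,e')$ entry is $\exp(-s\ell(e'))$ if $ee'$ is a reduced path, and $0$ otherwise. It is irreducible, and $h(H)>0$ is the value of $s$ for which its spectral radius is $1$. We use the following standard consequences.
\begin{enumerate}
\item[(H1)] Shortening an edge, or collapsing a nontrivial subtree, strictly increases $h(H)$.
\item[(H2)] The number of cyclically reduced loops of length at most $t$ which begin with a given oriented edge is $e^{(h(H)+o(1))t}$.
\item[(H3)] The entropy of a rose with petal lengths $l_1,\dots,l_k$ solves $\sum_i(1+e^{hl_i})^{-1}=1/2$.
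\end{enumerate}
If all embedded circles of $H$ have length at least $g$, a reduced path of length $t$ crosses $O(t/g+1)$ natural edges. Hence:
\begin{enumerate}
\item[(H4)] $H$ contains an embedded circle of length $O(1/h(H))$.
\end{enumerate}

\begin{lemma}\label{displace}
Let a group act freely on a metric tree, and let $g_1,g_2$ be elements which do not commute. The set of points moved at most $D$ by both has diameter at most $5D$.
\end{lemma}
\begin{proof}
Such points are within $D/2$ of both axes, and both translation lengths are at most $D$. If two of the points were more than $5D$ apart, the axes would share a segment longer than $4D$, and $[g_1,g_2]$ would fix its midpoint.
\end{proof}

\subsection{Folds}
A \emph{labelled graph} is a graph with a map to $Y$ taking vertices to vertices and edges to edges. An oriented edge is labelled by its image, and inherits its length. The graph is \emph{folded} if the map is an immersion; a connected folded graph has entropy at most $h(Y)$. A \emph{fold} identifies two oriented edges with the same origin and the same label.

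A labelled graph is \emph{taut} if its map to $Y$ is a homotopy equivalence and every vertex is the origin of two edges with different labels. A taut graph is a core graph, and its natural edges are labelled by reduced paths. A fold of a taut graph is a homotopy equivalence onto a taut graph, and the only folded taut graph is $Y$ (Stallings \cite{stallings}).

Let $f\colon X\to Y$ be a homotopy equivalence taking vertices to vertices and edges to reduced, possibly trivial, edge paths; we ignore parametrizations. Collapsing the forest of edges with trivial image and subdividing the others gives a labelled graph $G(f)$. We call $f$ \emph{taut} if $G(f)$ is.

\begin{lemma}\label{taut}
There is a constant $C_0$ such that each class in $\B(X,Y;L)$ contains a taut map $f$ with
\begin{equation}\label{budget}
\ell(f(a))\leq L\ell(a)+C_0\quad\text{for every edge $a$ of $X$.}
\end{equation}
\end{lemma}
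\begin{proof}
Take an $L$-Lipschitz map, move the images of the vertices to nearby vertices, and tighten. This gives \eqref{budget}. Among the maps of this kind in the class which satisfy \eqref{budget}, minimize $|G(f)|$. If all edges leaving some vertex of $G(f)$ had the same label, we could push the image of that vertex across the label. This would decrease $|G(f)|$ and lengthen no edge.
\end{proof}

\section{Twisting systems}\label{twisting}

Let $f$ be taut, and let $G(f)=G_0\to G_1\to\dots\to G_N=Y$ be a sequence of folds. A \emph{site} is a triple $(t,H,e)$, where $H\subset G_t$ is a folded connected core subgraph of rank at least $2$, and $e$ is an edge of $G_t$ outside $H$ which the fold $G_t\to G_{t+1}$ identifies with an edge of $H$. The \emph{rank} of the site is that of $H$; it is at most $n-1$. Its \emph{multiplicity} is the vector $c$, indexed by the edges $a$ of $X$, where $c(a)$ is the number of times the image of $a$ in $G_t$ crosses $e$ in either direction. Since $X\to G_t$ is onto, $c\neq0$.

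A \emph{twisting system} for $f$ is a possibly empty list of sites $(t_i,H_i,e_i)$ in one such sequence, with $t_1<\dots<t_s$, such that
\begin{equation}\label{avoid}
e_j\text{ is not in the image of }H_i\text{ whenever }i<j.
\end{equation}
Any sublist is again a twisting system. The \emph{value} of the system is
\begin{equation}\label{lp}
\max\Bigl\{\sum_i\mu_ih(H_i):\ \mu_i\geq0,\ \sum_i\mu_ic_i(a)\leq\ell(a)\text{ for all }a\Bigr\}.
\end{equation}
Twisting systems do not depend on the edge lengths of $X$ and $Y$, although their values do.

\begin{lemma}\label{dickson}
Let $\mathcal S$ be a family of twisting systems, for various taut maps, which is closed under taking sublists. There is a finite subfamily such that, for any edge lengths on $X$ and $Y$, every value in $\mathcal S$ is at most some value in the subfamily.
\end{lemma}
\begin{proof}
The program \eqref{lp} has at most $E$ constraints besides positivity, so it has an optimal solution with at most $E$ nonzero coordinates. It therefore suffices to consider systems with $s\leq E$. Sort these into finitely many types according to $s$ and the homeomorphism types of the $H_i$. Within a type, record the integers $c_i(a)$ and the number of edges with each label on each natural edge of each $H_i$. By (H1), the value is a nonincreasing function of this vector of nonnegative integers. By Dickson's lemma, any set of such vectors has finitely many minimal elements.
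\end{proof}

We can thus define $\Theta=\Theta(X,Y)$ to be the largest value of any twisting system. A system of value $\Theta$ is called \emph{optimal}. Applying the lemma to the remaining systems, we find $\delta>0$ such that
\begin{equation}\label{gap}
\text{every value other than $\Theta$ is at most $\Theta-2\delta$.}
\end{equation}

\begin{lemma}\label{lower}
$|\B(X,Y;L)|\geq e^{(\Theta-o(1))L}$.
\end{lemma}
\begin{proof}
Fix a taut $f$ with an optimal system and an optimal solution $\mu$. We may assume that all $\mu_i>0$. Let $e_i'\subset H_i$ be the edge with which $e_i$ is folded, both being oriented away from their common origin, and put $C_1=\max_a\ell(f(a))/\ell(a)$. Choose cyclically reduced loops $\gamma_i$ in $H_i$ which begin with $e_i'$ and have length at most $\mu_i(L-C_1)$. By (H2) there are $e^{(\Theta+o(1))L}$ choices of $\gamma=(\gamma_i)$.

The self-map of $G_{t_i}$ which sends $e_i$ to $\gamma_ie_i$ and fixes the other edges is a homotopy equivalence. Inserting these maps into the sequence of folds gives a homotopy equivalence $f_\gamma\colon X\to Y$. After the next fold $\gamma_ie_i$ lies in the image of $H_i$, so by \eqref{avoid} the later insertions do not affect it. Thus $f_\gamma$ arises from $f$ by replacing the label of each edge of $G_0$ over $e_i$ with the label of $\gamma_ie_i'$. The new label is a reduced path which begins and ends with the old one. So $f_\gamma$ is taut, and
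\[
\ell(f_\gamma(a))=\ell(f(a))+\sum_ic_i(a)\ell(\gamma_i)\leq L\ell(a).
\]
The map $f_\gamma$ and the sizes $|\gamma_i|$ determine $\gamma$, because $c_i\neq0$ and $H_i$ is folded.

It remains to show that a homotopy class contains only $L^{O(1)}$ of the maps $f_\gamma$. They all factor through the same quotient $X'$ of $X$ by a forest, and the first and last edges of the image of each edge of $X'$ do not depend on $\gamma$. Fix a lift $\tilde v$ of each vertex of $X'$ to the universal cover. By tautness, there is a line through $\tilde v$ which every lifted $f_\gamma$ maps to a geodesic line. Homotopic maps have lifts which are equivariant for the same isomorphism and a bounded distance apart, so this geodesic is the same for all of them. The image of $\tilde v$ is moved $O(L)$ by the images of two fixed noncommuting deck transformations. By Lemma \ref{displace} it has $O(L)$ possible positions on the geodesic. These positions determine the map.
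\end{proof}

\section{Counting sequences of folds}\label{counting}

The next theorem is the converse of Lemma \ref{lower}. The idea is that long stretches of a sequence of folds can be described very cheaply, except when a long edge is being wrapped around a small subgraph.

\begin{theorem}\label{upper}
Let $v\geq0$. The number of taut maps which satisfy \eqref{budget}, and all of whose twisting systems have value at most $v$, is at most $e^{(v+o(1))L}$.
\end{theorem}

\begin{proof}
Fix $\eta>0$. Choose integers $r_0=1,m_0,r_1,m_1,\dots,r_{E+1}$ in this order, with $r_{j+1}=4m_j+2$, and with $m_j\geq r_j$ sufficiently large in terms of $r_j$, $\eta$ and $Y$.

\emph{Step 1: folding in rounds.} Let $G$ be a taut graph with $|G|>Er_{E+1}$. For some $j\in\{0,\dots,E\}$, no natural edge has size in $(r_j,r_{j+1}]$. Call the natural edges of size greater than $r_{j+1}$ \emph{arcs}; there is at least one. Let $\Sigma$ be the union of the natural vertices and the other natural edges. Then $|\Sigma|\leq Er_j$, and $G$ is obtained by attaching the ends of the arcs to $\Sigma$. A \emph{round} consists of three operations.
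\begin{enumerate}
\item[(a)] Fold inside $\Sigma$ until it is folded. We keep the name $\Sigma$.
\item[(b)] For each end of each arc in turn, take the longest initial segment of size at most $m_j$ whose label can be read along a path in $\Sigma$ starting at the attaching vertex. Fold the segment onto that path, edge by edge. We call the path a \emph{track}. This leaves $\Sigma$ unchanged, shortens the arc, and moves its attaching vertex.
\item[(c)] If no track has size $m_j$, find two ends, attached at the same vertex, whose initial segments of size $m_j$ have the same label. Fold these segments together.
\end{enumerate}
The ends required in (c) exist. Indeed, in that case no end can be folded further into $\Sigma$, and every arc still has size greater than $2m_j+2$. If all common initial segments had size less than $m_j$, identifying them would produce a folded taut graph with a vertex of valence two in the middle of an arc. But $Y$ has no such vertex.

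A round decreases the size by at least $m_j$. Fix one round for each isomorphism class of taut graphs of size greater than $Er_{E+1}$. Starting from any taut $G$ and repeating, we reach one of finitely many \emph{terminal} graphs. The \emph{cost} of a track is its length times the entropy of the component of $\Sigma$ containing it. Let $\kappa(G)$ be the total cost of the tracks in all the rounds.

\emph{Step 2: a weighted count.} Put $W(G)=\exp(-\kappa(G)-\eta|G|)$. We claim that, for every taut $G'$,
\begin{equation}\label{kraft}
\sum_{G\to G'}W(G)\leq\tfrac12W(G'),
\end{equation}
the sum being over the $G$ whose round ends in $G'$.

Fix $j$ and undo the round. Operation (c), if it took place, is determined by the trivalent vertex it created and a direction there, so there are at most $2E+1$ possibilities. Next we locate $\Sigma$ in the resulting graph. Each component of $\Sigma$ either contains a circle or carries at least three ends of arcs, since this was true in $G$ and is preserved by (a) and (b). So each component contains a natural vertex, and the number of possibilities for $\Sigma$ is bounded in terms of $r_j$.

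Operation (b) is undone by specifying its tracks, of which there are at most $2E$. By the definition of entropy, the sum of $e^{-\text{cost}}$ over the reduced paths of size at most $m_j$ in $\Sigma$ is $e^{o(m_j)}$, as $m_j\to\infty$ with $r_j$ fixed. Finally, (a) is undone by specifying the original labelled graph $\Sigma$ and the attaching vertices, and the number of choices is again bounded in terms of $r_j$.

Hence the index $j$ contributes at most $e^{o(m_j)-\eta m_j}W(G')$ to the sum. For $m_j$ large this is at most $W(G')/(2E+2)$, which proves \eqref{kraft}. Summing over the number of rounds, we obtain
\begin{equation}\label{finite}
\sum_{G\text{ taut}}W(G)\leq2\sum_{G\text{ terminal}}W(G)<\infty.
\end{equation}

\emph{Step 3: bounding the cost.} Let $f$ be as in the theorem. Fold $G(f)$ by rounds, and then fold the terminal graph to $Y$ in any way. Only tracks in components of rank at least $2$ have positive cost. A track is a reduced path, so at most $2Er_j$ of its edges lie outside the core $H$ of its component. These edges cost $O(r_j)\leq\eta m_j$ per round, hence at most $\eta|G(f)|$ in all. Each remaining edge gives a site $(t,H,e)$, of cost $h(H)\ell(e)$. Call one of these sites \emph{bad} if $e$ lies in the image of the subgraph of an earlier one, and \emph{good} otherwise.

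The number of bad sites is bounded independently of $f$. To see this, let $K_t\subset G_t$ be the union of the images of the subgraphs $H$ of our sites up to time $t$. Each $H$ is immersed in $G_t$, so its image is a core graph and a union of natural edges. These natural edges have size at most $|H|\leq Er_E$, whence $|K_t|\leq E^2r_E$.

The integer $b_1(K_t)-b_0(K_t)$ lies between $0$ and $n-1$. It does not decrease when $K_t$ is replaced by its image, since $H_1(K_t)$ injects into $H_1(G_t)=H_1(G_{t+1})$. It increases strictly when we add a connected core graph of rank at least $2$ which is not contained in that image. So there are fewer than $n$ such additions. Between them $|K_t|$ does not increase, and each bad site identifies two edges of $K_t$. There are therefore at most $nE^2r_E$ bad sites.

The good sites $(t_i,H_i,e_i)$ form a twisting system. No edge of $G_0$ maps to both $e_i$ and $e_j$ with $i<j$, because $e_i$ is folded into $H_i$. Consequently
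\[
\sum_i\ell(e_i)c_i(a)\leq\ell(f(a))\leq(L+O(1))\ell(a)
\]
for every $a$. As the system has value at most $v$, the good sites cost at most $v(L+O(1))$. Altogether
\[
\kappa(G(f))\leq vL+\eta|G(f)|+O_{\eta,v}(1).
\]
We have $|G(f)|\leq CL$ with $C=C(X,Y)$. By \eqref{finite} there are $O_{\eta,v}(e^{(v+2C\eta)L})$ possible graphs $G(f)$. Each of them comes from boundedly many $f$, and $\eta$ was arbitrary.
\end{proof}

\section{Applications to Outer space}\label{outer}

We will need the following estimate in the free factor complex.

\begin{theorem}[Bestvina--Feighn, {\cite[Lemma 3.3]{bf}}]\label{bfthm}
Let $G$ be a marked graph, and let $\alpha$ be a primitive conjugacy class whose reduced loop crosses some edge of $G$ at most $k$ times. Then $\langle\alpha\rangle$ is within $6k+13$ of the free factor defined by any proper connected noncontractible subgraph of $G$.
\end{theorem}

\begin{theorem}\label{general}
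Let $X,Y$ be points of the Outer space of rank $n\geq3$. Then $\Theta=\Theta(X,Y)$ is positive, and
\[
\lim_{L\to\infty}\frac1L\log|\B(X,Y;L)|=\Theta.
\]
There are $\delta>0$ and $D$ such that all but $O(e^{(\Theta-\delta)L})$ elements of $\B(X,Y;L)$ have the following two properties.
\begin{enumerate}
\item They are represented by a taut map with an optimal twisting system.
\item They move a fixed vertex of the free factor complex by at most $D$.
\end{enumerate}
\end{theorem}
\begin{proof}
The limit follows from Lemmas \ref{taut} and \ref{lower} and Theorem \ref{upper}. It is positive because the automorphisms $x_3\mapsto x_3w$, with $w\in\langle x_1,x_2\rangle$, are distinct in $\Out(F_n)$ and have Lipschitz constants $O(|w|+1)$. Property (1) follows from Theorem \ref{upper} and \eqref{gap}.

Let $\phi$ have property (1). Take an optimal solution of \eqref{lp} with at most $E$ nonzero coordinates. Some site $(t,H,e)$ then has $\mu h(H)\geq\Theta/E$. Both factors are bounded above, so both are bounded below. The bound on $\mu$ shows that the multiplicity of the site is bounded. The bound on $h(H)$ shows, by (H4), that $H$ contains an embedded circle $\beta$ of bounded length.

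Mark $G_t$ by its map to $Y$, and fix an embedded circle $\alpha$ of $X$. The class $\phi(\alpha)$ crosses $e$ boundedly many times, so by Theorem \ref{bfthm} it is at bounded distance from $\beta$. As $\beta$ has bounded length in $Y$, it belongs to a finite set of classes. This proves (2).
\end{proof}

\begin{remark}
By Lemma \ref{dickson}, $\Theta(X,Y)$ is a piecewise linear function of $X$ on each open simplex of Outer space. That lemma does not list the relevant linear programs, and we have a closed formula only in the case treated next.
\end{remark}

\section{Roses}\label{rosesec}

Let $X$ be a rose with petals $x_1,\dots,x_n$ of lengths $\ell_1\leq\dots\leq\ell_n$, and let $Y$ be a rose with petals $y_1,\dots,y_n$ of lengths $\ell_1'\leq\dots\leq\ell_n'$. Put $h_1=0$. For $k\geq2$ let $h_k$ be the entropy of the subrose $y_1\cup\dots\cup y_k$, so that
\[
\sum_{i=1}^k\frac1{1+e^{h_k\ell_i'}}=\frac12.
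\]
The $h_k$ increase strictly. Moreover,
\begin{equation}\label{hk}
h_j<(2j-3)h_2\qquad(j\geq3).
\end{equation}
Indeed, $z=e^{h_2\ell_2'}$ is at least $3$, so $(j-1)/(1+z^{2j-3})\leq1/(1+z)$. The sum defining $h_j$ is therefore less than $1/2$ at $(2j-3)h_2$.

\begin{lemma}\label{entropy}
If $(t,H,e)$ is a site of rank $k$, then $h(H)\leq h_k$. Equality holds only if $H$ maps isomorphically to a subrose formed by $k$ shortest petals of $Y$.
\end{lemma}
\begin{proof}
The homology of $H$ injects into that of $Y$. So the subgraph $H^{(j)}$ formed by the edges with labels $y_1,\dots,y_j$ has first Betti number at most $j$. Choose a maximal tree of $H$ which contains a maximal forest of every $H^{(j)}$. At most $j$ edges outside the tree lie in $H^{(j)}$. Collapsing the tree therefore gives a rose whose $j$th shortest petal has length at least $\ell_j'$. Both assertions now follow from (H1), since $H$ is folded.
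\end{proof}

From now on ``petal'' means a petal of $X$, or its image in some $G_t$.

\begin{lemma}\label{crossing}
Let $(t,H,e)$ be a site of rank at least $k$. There is a set $S$ of $k$ petals such that every edge of $G_t$ outside $H$ is either crossed by a petal outside $S$, or crossed at least twice by every petal in $S$.
\end{lemma}
\begin{proof}
The conclusion passes to subsets of $S$, so assume $k=\rank H$. The petals form a basis of $H_1(G_t;\Q)$. Choose $S$ so that the petals outside $S$ form a basis modulo $H_1(H;\Q)$. Let $d$ be an edge outside $H$ which none of these crosses. Then $H_1(G_t;\Q)$ is spanned by cycles avoiding $d$, so $d$ separates. Both sides have positive rank, because $G_t$ is a core graph. The petals outside $S$ lie on the side of the base point, so $H$ lies on the other side. The side of the base point thus has rank at most $n-k$, and contains no further petal. Hence each petal in $S$ crosses $d$, necessarily at least twice.
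\end{proof}

\begin{theorem}\label{roses}
For roses $X$ and $Y$ as above,
\begin{equation}\label{formula}
\Theta(X,Y)=\tfrac12h_2\ell_1+h_2\ell_3+h_3\ell_4+\dots+h_{n-1}\ell_n.
\end{equation}
For all but $O(e^{(\Theta-\delta)L})$ elements $\phi$ of $\B(X,Y;L)$, the petals of equal length in $X$, and those in $Y$, can be renumbered so that $\phi\langle x_1,\dots,x_k\rangle$ is conjugate to $\langle y_1,\dots,y_k\rangle$ for all $2\leq k\leq n-1$.
\end{theorem}

\begin{proof}
Write $\Theta_0$ for the right side of \eqref{formula}. Consider the isomorphisms
\[
x_1\mapsto wy_1w^{-1},\qquad x_2\mapsto wy_2w^{-1},\qquad x_k\mapsto y_kw_k\quad(k\geq3),
\]
where $w\in\langle y_1,y_2\rangle$ has length at most $(L\ell_1-\ell_2')/2$, and $w_k\in\langle y_1,\dots,y_{k-1}\rangle$ has length at most $L\ell_k-\ell_k'$. They are $L$-Lipschitz. They lie in distinct outer classes, because the unique conjugate with $x_1\mapsto y_1$ and $x_2\mapsto y_2$ sends $x_3$ to $w^{-1}y_3w_3w$, which determines $w$. Hence $\Theta\geq\Theta_0$.

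\emph{The upper bound.} Take a twisting system and an optimal solution $\mu$ of \eqref{lp}, and delete the sites with $\mu_i=0$. For $2\leq k\leq n-1$, let $S_k$ be the set of $k$ petals which Lemma \ref{crossing} gives for the earliest site of rank at least $k$. If there is no such site, take any $k$ petals. By \eqref{avoid}, the edge of any later site has a preimage outside the subgraph of that earliest site. So the multiplicity $c$ of any site of rank at least $k$ satisfies
\begin{equation}\label{star}
c(x)\geq1\text{ for some }x\notin S_k,\quad\text{or}\quad c(x)\geq2\text{ for all }x\in S_k.
\end{equation}
Write $S_2=\{p,q\}$ with $\ell(p)\leq\ell(q)$. Define linear forms
\[
\Lambda_2(c)=\tfrac12c(p)+\sum_{x\notin S_2}c(x),\qquad\Lambda_k(c)=\sum_{x\notin S_k}c(x)\quad(k\geq3),
\]
and put $\Lambda=\sum_{k=2}^{n-1}(h_k-h_{k-1})\Lambda_k$.

Let $c$ be the multiplicity of a site of rank $r$. By \eqref{star}, $\Lambda_2(c)\geq1$. If $\Lambda_k(c)\geq1$ for all $k\leq r$, then $\Lambda(c)\geq h_r$. Otherwise let $j\geq3$ be the largest index at most $r$ with $\Lambda_j(c)=0$. By \eqref{star}, $c\geq2$ on the $j$ petals of $S_j$. This gives $\Lambda_2(c)\geq2j-3$, whether or not $S_j$ contains $S_2$. By \eqref{hk},
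\[
\Lambda(c)\geq(2j-3)h_2+h_r-h_j>h_r.
\]
Using Lemma \ref{entropy}, we conclude that
\begin{equation}\label{chain}
\sum_i\mu_ih(H_i)\leq\Lambda\Bigl(\sum_i\mu_ic_i\Bigr)\leq\Lambda(\ell)\leq\Theta_0.
\end{equation}
The last inequality holds because $\Lambda_2(\ell)\leq\frac12\ell_1+\ell_3+\dots+\ell_n$, and $\Lambda_k(\ell)\leq\ell_{k+1}+\dots+\ell_n$ for $k\geq3$. This proves \eqref{formula}.

\emph{The case of equality.} By Theorem \ref{general} it remains to consider a class $\phi$ with an optimal system. Equality in \eqref{chain} has four consequences.
\begin{enumerate}
\item[(i)] Each $H_i$ is a subrose of $Y$ formed by shortest petals.
\item[(ii)] A site of rank $r$ has $\Lambda_k(c)=1$ for $k\leq r$, and $\Lambda_k(c)=0$ for $k>r$.
\item[(iii)] $\sum_i\mu_ic_i(x)=\ell(x)$ for every petal $x\neq q$.
\item[(iv)] Each $S_k$ consists of $k$ shortest petals of $X$.
\end{enumerate}
By \eqref{star} and $\Lambda_2(c)=1$, there are two kinds of sites. A site of the first kind is crossed exactly once by the petals outside $S_2$, taken together, and is not crossed by $p$. A site of the second kind is crossed at least twice by each of $p$ and $q$, and by no other petal. By (iii) for $p$, there is a site of the second kind. Applying (ii) to it gives $S_2\subset S_k$ for every $k$.

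Let $x\notin S_2$. The sites crossed by $x$ are of the first kind, and their weights $\mu_i$ add up to $\ell(x)\geq\ell(q)$. The petal $q$ cannot cross all of them, as it also crosses a site of the second kind. So there is a site $\sigma_x$ which is crossed once by $x$ and by no other petal. By (ii), $x\notin S_k$ if and only if $\sigma_x$ has rank at least $k$. It follows that $S_2\subset S_3\subset\dots\subset S_{n-1}$.

Now fix $k$, and let $(t,H,e)$ be the earliest site of rank at least $k$. For each $x\notin S_k$, the edge of $\sigma_x$ has a preimage $d_x$ in $G_t$. It lies outside $H$, and is crossed once by $x$ and by no other petal. The signed crossing numbers with the $d_x$ are $n-k$ independent functionals on homology. So removing the open edges $d_x$ leaves a connected graph $G^\circ$ of rank $k$, which contains $H$ and the petals in $S_k$.

These petals generate a free factor of $\pi_1G_t$ of rank $k$ lying in $\pi_1G^\circ$, so they generate $\pi_1G^\circ$. The subgraph $H$ has rank at least $k$, so it also carries $\pi_1G^\circ$. By (i), $\phi\langle S_k\rangle$ is conjugate to the group generated by $k$ shortest petals of $Y$. These sets of petals of $Y$ are nested, as one sees in homology. Together with (iv) this proves the theorem.
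\end{proof}

\section{Counting bases}\label{basesec}

Let $B_n(L)=\{\phi\in\Aut(F_n):\|\phi\|\leq L\}$, and put
\[
\rho_2=\sqrt3,\qquad\rho_n=(2n-3)\rho_{n-1}.
\]
For the rose $R$ with petals of length $1$ we have $h_k=\log(2k-1)$, so $\Theta(R,R)=\log\rho_n$. In this section and in Theorem \ref{density}, $L$ tends to infinity through integers congruent to a fixed $L_0\in\{0,1\}$ modulo $2$. The constants may depend on $L_0$.

\subsection{Rank two}
We need the following classical facts.

\begin{theorem}[Nielsen; Kassel--Reutenauer, see {\cite[Sections 3 and 4]{kr}}]\label{ranktwo}
Abelianization identifies $\Out(F_2)$ with $\GL(2,\Z)$. A primitive element of $F_2$ is determined up to conjugacy by its image $(u,v)\in\Z^2$, and has cyclic length $|u|+|v|$. A basis whose elements have cyclic lengths $a$ and $b$ has exactly $a+b-1$ conjugates in which both elements are cyclically reduced.
\end{theorem}

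The last statement says that the two axes in the Cayley tree meet in a segment of length $a+b-2$. Let the columns of $A\in\GL(2,\Z)$ have $\ell^1$ norms $a$ and $b$, and put
\[
r=\Bigl\lfloor\frac{L-a}2\Bigr\rfloor,\quad s=\Bigl\lfloor\frac{L-b}2\Bigr\rfloor,\quad\omega_L(A)=(a+b+2|r-s|)\,3^{\min(r,s)}.
\]
The elements of $B_2(L)$ with matrix $A$ correspond to the vertices within $r$ of the first axis and within $s$ of the second. There are none unless $r,s\geq0$, and then there are $\omega_L(A)-1$. To check this, suppose $s\leq r$ and sort the vertices by their nearest point on the union of the axes. The common segment accounts for $(a+b-2)3^s+1$ of them, each remaining ray of the first axis for $(3^s-1)/2$, and each remaining ray of the second for $(r-s)3^s+(3^s-1)/2$.

We have $\omega_L=3^{(L-L_0)/2}\omega_{L_0}$, and $\omega_{L_0}$ is summable over $\GL(2,\Z)$. By dominated convergence,
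\begin{equation}\label{base}
|B_2(L)|\sim c_2\rho_2^L,\qquad c_2=3^{-L_0/2}\sum_A\omega_{L_0}(A).
\end{equation}
Moreover, the matrix of a random element of $B_2(L)$ converges in law to the probability measure $\nu$ proportional to $\omega_{L_0}$.

\subsection{Triangular automorphisms}
Write $F_k=\langle x_1,\dots,x_k\rangle$. Call $\tau\in\Aut(F_n)$ \emph{triangular} if $\tau(F_k)$ is conjugate to $F_k$ for $2\leq k\leq n-1$. Let $T_n(L)$ be the set of triangular elements of $B_n(L)$; in particular $T_2(L)=B_2(L)$. The matrix of a triangular automorphism is block upper triangular, with diagonal blocks $A\in\GL(2,\Z)$ and $\epsilon_3,\dots,\epsilon_n\in\{\pm1\}$. We call its entries $t_{ij}$ with $i<j$ and $j\geq3$ the \emph{free entries}.

\begin{lemma}\label{triangular}
We have $|T_n(L)|\sim c_nL^{n-2}\rho_n^L$, where, with $q=2n-3$,
\[
c_n=c_{n-1}\,\frac{2(q+1)^2}{q^2(q-1)}\Bigl(1+\frac2{\rho_n^2-2n+1}\Bigr).
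\]
Let $Q$ be odd. For a random element of $T_n(L)$, the block $A$, the signs, and the vector of free entries modulo $Q$ are asymptotically independent. The limiting law of $A$ is $\nu$, and the other two are uniform.
\end{lemma}
\begin{proof}
We use induction, starting from \eqref{base}. The subgroup $F_{n-1}$ is malnormal, and an automorphism preserving it sends $x_n$ into $F_{n-1}x_n^{\pm1}F_{n-1}$. So a triangular $\tau$ can be written uniquely as
\[
\tau(x_i)=g\psi(x_i)g^{-1}\quad(i<n),\qquad\tau(x_n)=gzg^{-1},\quad z=ux_n^{\pm1}v.
\]
Here $g$ is trivial or ends in $x_n^{\pm1}$, the automorphism $\psi$ of $F_{n-1}$ is triangular, and $u,v\in F_{n-1}$. Put $M=L-2|g|$, which has the parity of $L$. Then $\|\tau\|\leq L$ if and only if $\psi\in T_{n-1}(M)$ and $|gzg^{-1}|\leq L$.

If $u,v\neq1$ there is no cancellation in $gzg^{-1}$, and the number of such $z$ is
\[
2\sum_{k=2}^{M-1}(k-1)(q+1)^2q^{k-2}\sim\frac{2(q+1)^2}{q^2(q-1)}Mq^M.
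\]
If $u=1$, write $gx_n^{\pm1}=g'v_0$, with $v_0\in F_{n-1}$ and with $g'$ trivial or ending in $x_n^{\pm1}$. Unless $v=v_0^{-1}$, we have $|gzg^{-1}|=|g'|+|v_0v|+|g|$. So there are $O(q^{L-|g|})$ choices of $z$ with $u=1$, and likewise with $v=1$.

There are $2(2n-1)^{j-1}$ choices of $g$ of length $j\geq1$. After division by $L^{n-2}\rho_n^L$, their total contribution is $O((2n-1)^j(q\rho_{n-1}^2)^{-j})$, uniformly in $L$. This is summable, because $2n-1<3q$. Dominated convergence gives the asymptotic formula, and shows that $|g|$ is bounded in probability.

Given $g$, the automorphism $\psi$ is uniform in $T_{n-1}(M)$ and independent of $z$. The count above shows that the sign in $z$ is asymptotically uniform, and that $|u|$ and $|v|$ tend to infinity in probability. Given the sign, $v\neq1$, and $|u|>0$, the word $u$ is uniform among the reduced words of its length.

The abelianization of such a word equidistributes modulo $Q$ (compare \cite{rivin06}). Indeed, the pair (last letter, residue) is an irreducible doubly stochastic Markov chain. It is aperiodic because $x_1^Q$ and $[x_1,x_2]$ give cycles of coprime lengths. The free entries in the last column are the abelianization of $uv$, so the induction is complete.
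\end{proof}

\subsection{Arbitrary automorphisms}
We regard permutations of the generators as automorphisms.

\begin{theorem}\label{bases}
For $n\geq3$,
\[
|B_n(L)|\sim(n!/2)^2c_n\,L^{n-2}\bigl(\sqrt3\cdot3\cdot5\cdots(2n-3)\bigr)^L.
\]
A random element of $B_n(L)$ is within $o(1)$, in total variation, of $\pi\tau\pi'$, where $\tau\in T_n(L)$ and the permutations $\pi,\pi'$ are independent and uniform.
\end{theorem}
\begin{proof}
Call $\phi$ exceptional if it is not of the form $\pi\tau\pi'$ with $\tau$ triangular. This depends only on the outer class. By Theorem \ref{roses}, there are $O(\rho_n^Me^{-\delta M})$ exceptional classes whose least height is $M$.

The representatives of such a class correspond to the vertices $v$ of the Cayley tree, and have heights $D(v)=\max_id(v,\phi(x_i)v)$. The function $D$ on the tree is convex, with slopes $0$ and $\pm2$, so it grows with slope $2$ away from the set where it is least. That set is a point or is contained in the union of the $n$ axes, and it has diameter $O(M)$ by Lemma \ref{displace}. So the class has $O(L(2n-1)^{(L-M)/2})$ representatives in $B_n(L)$. Since $2n-1<\rho_n^2$, summing over $M\leq L$ shows that the number of exceptional elements is exponentially smaller than $\rho_n^L$.

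By Lemma \ref{triangular}, almost every $\tau\in T_n(L)$ has all its free entries nonzero. For such $\tau$ and $k\geq3$, the $k$th column of the matrix is the only one with exactly $k$ nonzero entries, and the $k$th row is the only one with exactly $n-k+1$. So a product $\pi\tau\pi'$ has exactly four expressions with a $\tau$ of this kind, which differ by interchanging $x_1$ and $x_2$ on either side. The theorem follows from Lemma \ref{triangular}.
\end{proof}

\section{Full irreducibility}\label{irred}

Let $V_k\subset\mathbb C^n$ be spanned by the standard vectors $\mathbf e_1,\dots,\mathbf e_k$. For $g\in\GL(n,\Z)$ and $A\in\GL(2,\Z)$, call the pair $(g,A)$ \emph{admissible} if $gV_k\neq V_k$ for $2\leq k\leq n-1$, and $gAv$ is not proportional to $v$ for any nonzero $v\in V_2$. We will need the following form of Hilbert's irreducibility theorem.

\begin{theorem}[see Serre, {\cite[Section 3.3 and Theorem 3.6.2]{serre}}]\label{hilbert}
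Let $P\in\Z[t_1,\dots,t_d,x]$ be monic in $x$ and irreducible over $\Q(t_1,\dots,t_d)$. There are $c<1$ and infinitely many primes $p$ such that the $t\in\Z^d$ for which $P(t,x)$ is reducible occupy at most $cp^d$ residue classes modulo $p$.
\end{theorem}

\begin{lemma}\label{sieve}
Let $\psi\in\Aut(F_n)$ have matrix $g$. The proportion of $\tau\in T_n(L)$ for which $(g,A)$ is admissible, but $\psi\tau$ is not fully irreducible, tends to $0$.
\end{lemma}
\begin{proof}
As $A$ converges in law, we may fix $A$ and the signs. If $\psi\tau$ is not fully irreducible, some power of its matrix preserves a nonzero proper rational subspace. By Theorem \ref{appendixthm} of the Appendix, the free entries then lie in a set of the kind considered in Theorem \ref{hilbert}. Apply Lemma \ref{triangular} with $Q$ a product of $k$ odd primes supplied by that theorem. The upper limit of the probability is at most $c^k$, for every $k$.
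\end{proof}

Let $\alpha_n$ be the probability that a permutation $\sigma$ of $\{1,\dots,n\}$ preserves none of the sets $\{1,\dots,k\}$, $2\leq k\leq n-1$. Let $\beta_n$ be the probability that this holds and also $\sigma\{1,2\}$ meets $\{1,2\}$. Put $\vartheta=\nu\{A:A\mathbf e_1=\pm\mathbf e_1\}$.

\begin{theorem}\label{density}
For $n\geq3$, the probability that an element of $B_n(L)$ is fully irreducible tends to
\[
p_n=\alpha_n-\vartheta\beta_n,\qquad0<p_n\leq1-\frac1n.
\]
With probability tending to $1-p_n$, the element itself fixes the conjugacy class of a nontrivial proper free factor.
\end{theorem}
\begin{proof}
By Theorem \ref{bases} and conjugation, we may consider $\sigma\tau$, with $\sigma$ a uniform permutation independent of $\tau\in T_n(L)$. If $(\sigma,A)$ is admissible, Lemma \ref{sieve} applies. If $\sigma V_k=V_k$ for some $2\leq k\leq n-1$, then $\sigma\tau$ fixes the conjugacy class of $F_k$.

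In the remaining case $\sigma A$ has an eigenvector in $V_2\cap\sigma V_2$. This space must be a coordinate line, spanned by $\mathbf e_j=\sigma\mathbf e_i$ with $i,j\leq2$, and then $A\mathbf e_j=\pm\mathbf e_i$. By Theorem \ref{ranktwo}, $\sigma\tau(x_j)$ is conjugate to $x_j^{\pm1}$.

The measure $\nu$ is invariant under permutations of rows and of columns, so this last case has limiting probability $\vartheta\beta_n$. Finally, $0<\alpha_n\leq1-1/n$, $\beta_n\leq\alpha_n$, and $\vartheta<1$.
\end{proof}

\begin{remark}
The column norms $(a,b)$ of $A$ are coprime. The pair $(1,1)$ occurs for $8$ matrices and every other coprime pair for $16$. Summing the series gives $\vartheta\approx0.105$ for either parity. Thus $p_3=\frac23(1-\vartheta)\approx0.597$, while $p_n=1-(1+4\vartheta)/n+O(n^{-2})$ for large $n$.
\end{remark}

In Outer space the answer depends on the base points.

\begin{theorem}\label{three}
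Let $n\geq3$.
\begin{enumerate}
\item Let $X_0$ be a rose with petal lengths $\ell_1\leq\dots\leq\ell_n$ and $\ell_2<\ell_n$. For all $X,Y$ in a neighborhood of $X_0$ in Outer space, the proportion of fully irreducible elements of $\B(X,Y;L)$ tends to $0$ exponentially in $L$.
\item For the rose $R$ with equal petals, $|\B(R,R;L)|\asymp L^{n-2}\rho_n^L$. For large $L$ the proportion of fully irreducible elements is bounded away from $0$ and $1$.
\item If $n\geq4$, there is a point $Y$ in the orbit of $R$ such that the proportion of fully irreducible elements of $\B(R,Y;L)$ tends to $1$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Choose $2\leq k\leq n-1$ with $\ell_k<\ell_{k+1}$, and let $\Theta=\Theta(X_0,X_0)$. By Theorem \ref{roses}, all but $O(e^{(\Theta-\delta)L})$ elements of $\B(X_0,X_0;L)$ fix the conjugacy class of the factor generated by the $k$ shortest petals. Choose $K>1$ with $K(\Theta-\delta)<\Theta/K$. The claim follows because, for $X$ and $Y$ near $X_0$,
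\[
\B(X_0,X_0;L/K)\subset\B(X,Y;L)\subset\B(X_0,X_0;KL).
\]

(2) Every class in $\B(R,R;L)$ has a representative of height at most $L+1$, which gives the upper bound. Now consider the elements of $B_n(L)$ of the form
\[
x_1\mapsto wx_1w^{-1},\qquad x_2\mapsto wx_2w^{-1},\qquad x_k\mapsto u_kx_kv_k\quad(k\geq3).
\]
Here $u_k,v_k\in F_{k-1}$, the word $w\in F_2$ begins with $x_1$ and has length $\lfloor(L-1)/2\rfloor$, the word $u_3$ begins with $x_2$, and $v_3$ ends with $x_2$. There are $\gg L^{n-2}\rho_n^L$ of them. They lie in distinct outer classes, since $w^{-1}u_3x_3v_3w$ is reduced and so determines $w$. They are triangular with $A=I$, and none is fully irreducible. On the other hand $(\sigma,I)$ is admissible for the cycle $\sigma\colon i\mapsto i+1$. By Lemma \ref{sieve}, almost all of their products with $\sigma$ are fully irreducible.

(3) Choose $\psi\in\Aut(F_n)$ whose matrix has no vanishing minor. This is possible because $\SL(n,\Z)$ is Zariski dense in $\SL(n)$. For any permutations $\pi,\pi'$, the matrix $g$ of $\pi'\psi\pi$ has the same property. So $gV_k\neq V_k$ for $2\leq k\leq n-1$, and $gV_2\cap V_2=0$ because $n\geq4$. Thus $(g,A)$ is admissible for every $A$. By Theorem \ref{bases} and Lemma \ref{sieve}, only $o(L^{n-2}\rho_n^L)$ elements of $\psi B_n(L+1)$ fail to be fully irreducible. Change the marking of $R$ to get $Y$ with $\B(R,Y;L)=\psi\B(R,R;L)$, and use (2).
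\end{proof}

\appendix
\section{Characteristic polynomials of restricted matrices}

Fix an admissible pair $(g,A)$ and signs $\epsilon_3,\dots,\epsilon_n$. Let $T(t)$ be the block upper triangular matrix with diagonal blocks $A,\epsilon_3,\dots,\epsilon_n$ and free entries $t=(t_{ij})\in\mathbb C^d$. Let $\chi_m(t,x)$ be the characteristic polynomial of $(gT(t))^m$.

\begin{theorem}\label{appendixthm}
Every $\chi_m$, $m\geq1$, is irreducible over $\Q(t)$. There is an $m=m(n)$ such that, for $t\in\Z^d$, if some $\chi_k(t,x)$ is reducible over $\Q$, then so is $\chi_m(t,x)$.
\end{theorem}
\begin{proof}
Every component of the hypersurface $\chi_1=0$ in $\mathbb C^{d+1}$ has dimension $d$. This hypersurface is the projection of
\[
\{(t,x,[v]):T(t)v=xg^{-1}v\}\subset\mathbb C^{d+1}\times\mathbb P^{n-1}.
\]
Stratify the latter set by the least $k\geq2$ with $v\in V_k$. The stratum $k=2$ is empty, by admissibility.

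For $k\geq3$ we have $v_k\neq0$, and $t\mapsto T(t)v$ is an affine map onto $\epsilon_kv_k\mathbf e_k+V_{k-1}$. So the equation can be solved exactly when $g^{-1}v\in V_k\setminus V_{k-1}$, and then $x$ is determined by $[v]$. The stratum is thus a bundle of affine spaces of dimension $d-k+1$ over an open subset of $\mathbb P(V_k\cap gV_k)$. For $k<n$ it has dimension at most $d-1$, since $gV_k\neq V_k$. For $k=n$ it is irreducible. Hence the hypersurface is irreducible, and $\chi_1$ is a power of an irreducible polynomial.

It follows that the Galois group of $\chi_1$ over $\Q(t)$ is transitive on its roots, and so on their $m$th powers. Thus $\chi_m$ is a power of an irreducible polynomial which is monic in $x$. To see that the exponent is $1$, it suffices to find a specialization with a simple root. Since $gV_{n-1}\neq V_{n-1}$, there is an $i<n$ with $g_{ni}\neq0$. Set all free entries other than $t_{in}$ equal to zero. Then $\chi_1=P_0(x)-t_{in}P_1(x)$, where $P_1$ has degree $n-1$ and leading coefficient $g_{ni}$. As $t_{in}\to\infty$, exactly one root is unbounded, and its $m$th power is a simple root of $\chi_m$.

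Finally, let $m$ be divisible by the order of every root of unity of degree at most $n^2$. Let $t\in\Z^d$, and suppose $\chi_k(t,x)$ is reducible. Then either $\chi_1(t,x)$ is reducible, or two of its distinct roots have the same $k$th power. In the second case their ratio is a root of unity of degree at most $n^2$, so they have the same $m$th power. In both cases $\chi_m(t,x)$ is reducible.
\end{proof}

\end{document}
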